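\documentclass[a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\dirac}[1]{\llbracket#1\rrbracket}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title[A Jensen inequality for branch points]{A Jensen inequality for the branch points of $Q$-valued minimizers with measurable coefficients}
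\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an inequality of Jensen type for $Q$-valued maps from an $m$-dimensional domain into the plane that minimize a Dirichlet energy with bounded measurable coefficients. It shows that Almgren's bound $m-2$ for the dimension of the singular set needs no regularity of the coefficients, even though unique continuation fails for the underlying equation. The inequality holds up to the boundary of an arbitrary bounded domain and limits how fast points of maximal multiplicity can accumulate there. No frequency function is used.
\end{abstract}
\maketitle

\section*{Introduction}
Bounds on the size of branch sets are usually obtained from Almgren's frequency function. For a Dirichlet minimizing $Q$-valued map on an $m$-dimensional domain it shows that the singular set has dimension at most $m-2$, \cite{Almgren}, \cite{DS}. It is also the basis of the proofs that this set is rectifiable, \cite{DMSV}, \cite{KW}, and that its points of multiplicity $Q$ have locally finite $\h^{m-2}$ measure, \cite{DMSV}.

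The monotonicity of the frequency is fragile in two ways. First, it requires regular coefficients. It persists, up to a bounded factor, for Lipschitz coefficients, \cite{GL}, but for $m\ge3$ there are elliptic equations with H\"older coefficients that have nontrivial solutions vanishing on an open set, \cite{Plis}, \cite{Miller}. Second, it is lost at the boundary. J.~Hirsch \cite{Hirsch} used holomorphic functions vanishing to infinite order to construct minimizers with smooth trace whose frequency is unbounded at boundary points, and minimizers whose branch points accumulate on a boundary set of full dimension.

One is led to ask whether anything controls the branch set in these situations. We show that for maps into the plane, the class containing Hirsch's examples, minimality alone does.

Let $\Omega\subset\R^m$, $m\ge2$, be open, bounded and connected. Let $A$ be a measurable field of symmetric matrices on $\Omega$ with $\Lambda^{-1}\le A\le\Lambda$, and set $L=\Div(A\nabla\,\cdot\,)$. We identify $\R^2$ with $\C$ and call $u\in W^{1,2}(\Omega,\A_Q(\C))$ a \emph{minimizer} if it minimizes
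\[
\int_\Omega\abs{Du}_A^2=\int_\Omega\sum_{i=1}^Q A\nabla u_i\cdot\overline{\nabla u_i}
\]
with respect to compactly supported perturbations. Minimizers are continuous, see Lemma \ref{lem:cont}. Let $\eta=\frac1Q\sum_iu_i$ be the average of $u$ and put
\[
v=\sum_{i=1}^Q\dirac{u_i-\eta},\qquad Z=\{x\in\Omega\colon v(x)=Q\dirac0\}.
\]
Thus $Z$ is the set where all $Q$ values of $u$ coincide.

\begin{theorem}\label{thm:main}
Let $Q\ge2$ and let $u$ be a minimizer. Let $f\ge0$ be bounded and measurable, and let $\chi\in W^{1,2}_0(\Omega)$ solve $-L\chi=f$. Then, with $C=C(m,Q,\Lambda)$,
\begin{multline}\label{eq:main}
\int_Z\chi^2\,d\h^{m-2}+\sup_{\epsilon>0}\frac1{\epsilon^2}\int_{\{\abs v<\epsilon\chi\}}\abs{Dv}_A^2\\
\le C\int_\Omega\abs{Dv}_A^2+C\int_{\{f>0\}}f\chi\Bigl(1+\log^+\frac{\chi}{\abs v}\Bigr).
\end{multline}
\end{theorem}

As in Jensen's formula, the zeros are counted with a weight of the type of a Green function, and they are paid for by a logarithmic mean. Unless $v\equiv Q\dirac0$, we can make the right hand side finite by taking $f$ supported away from $Z$. The main consequences are the following.
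\begin{itemize}
\item[(i)] For every $m$, $Q$ and every measurable $A$, the singular set of a minimizer has $\sigma$-finite $\h^{m-2}$ measure, and so has dimension at most $m-2$.
\item[(ii)] If the values of $u$ do not coincide identically, then $\h^{m-2}(Z)$ is locally finite, with a bound that is linear in a logarithmic growth index. In particular minimizers have a unique continuation property that solutions of $L$ do not have.
\item[(iii)] If moreover $A$ is the identity and $\partial\Omega$ is $C^2$, then $\int_Z\dist(x,\partial\Omega)^2\,d\h^{m-2}$ is finite, whatever the boundary values are.
\end{itemize}
As far as we know, for general measurable $A$ it was not even known that the singular set has Lebesgue measure zero. The proof uses the complex structure of the target, and we make no claim for targets of dimension three or more.

The values of $v$ are the roots of a polynomial. Our competitors are the roots of
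\begin{equation}\label{eq:block}
\prod_{i=1}^Q\bigl(w-v_i(x)\bigr)-s\,\chi(x)^Q,\qquad s\in\C,
\end{equation}
and we average their energies over $s$. Averaging over a family of competitors is a classical device, see e.g. \cite{HKL}. It works here because, for a suitable distribution of $s$, the passage from the roots of $P$ to the roots of $P-s$ is a contraction in the mean. This is a case of the Ohsawa--Takegoshi extension theorem \cite{OT} with the optimal constant of Z.~B\l ocki \cite{Blocki} and of Q.~Guan and X.~Zhou \cite{GZ}. We give a short direct proof.

In Section \ref{sec:cont} we prove that minimizers are continuous. In Section \ref{sec:comp} we construct the competitors and estimate the energy on the sublevel sets of $\abs v$. In Section \ref{sec:measure} this estimate is turned into a bound on the measure of $Z$. Section \ref{sec:appl} contains the applications to the singular set, to unique continuation, to the boundary and to nonquadratic energies.

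\section{Continuity of minimizers}\label{sec:cont}
We use the notation of \cite{DS}: $\G$ is the metric on $\A_Q=\A_Q(\C)$ and $\abs S=\G(S,Q\dirac0)$. From \cite[Chapter 2]{DS} we use Almgren's bi-Lipschitz embedding of $\A_Q$ into a Euclidean space, the description of Sobolev maps through it, their approximate differentiability almost everywhere, the chain rule and the Poincar\'e inequality. For the scalar operator $L$ we use the De Giorgi--Nash--Moser theory, \cite[Chapter 8]{GT}. We write $\langle p,q\rangle=Ap\cdot q$ and $\abs p_A^2=\langle p,p\rangle$. Constants $c,C>0$ depend only on $m,Q,\Lambda$ unless we say otherwise.

Since $\abs{Du}_A^2=\abs{Dv}_A^2+Q\abs{\nabla\eta}_A^2$, the average $\eta$ solves $L\eta=0$ and $v$ is itself a minimizer. Hence $\eta$ is continuous, and we may restrict our attention to $v$.

We will twice need the following barrier. Let $E\subset B_1$ with $\abs E\ge\frac12\abs{B_1}$, and let $\omega\in W^{1,2}_0(B_{3/2})$ solve $-L\omega=\mathbf 1_E$. Then
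\begin{equation}\label{eq:barrier}
0\le\omega\le C\ \text{ in }B_{3/2},\qquad \omega\ge c\ \text{ in }B_1 .
\end{equation}
The first bounds follow from the maximum principle. Testing with a cutoff function gives $\int_E\omega=\int\abs{\nabla\omega}_A^2\ge c$, and the weak Harnack inequality gives the lower bound.

\begin{lemma}\label{lem:cont}
Let $v$ be a minimizer with average zero. Then $v$ has a continuous representative. There is $\alpha=\alpha(m,Q,\Lambda)>0$ such that
\begin{equation}\label{eq:decay}
\sup_{B_r(x)}\abs v\le C\Bigl(\frac rR\Bigr)^\alpha\sup_{B_R(x)}\abs v
\end{equation}
whenever $v(x)=Q\dirac0$, $r<R$ and $B_R(x)\subset\subset\Omega$.
\end{lemma}

The proof combines a retraction in the spirit of \cite[Chapter 3]{DS} with L.~Caffarelli's use of the weak Harnack inequality for systems, \cite{Caffarelli}.

\begin{proof}
\emph{Step 1: boundedness.} Let $\varphi\in W^{1,2}$ be bounded and compactly supported, with $\abs v\abs{\nabla\varphi}\in L^2$. Comparing $v$ with $(1+t\varphi)v$ gives
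\begin{equation}\label{eq:outer}
\int\varphi\abs{Dv}_A^2+\abs v\,\langle\nabla\varphi,\nabla\abs v\rangle=0 .
\end{equation}
Choose $\varphi=\zeta(1+\abs v^2)^{-1/2}$ with a test function $\zeta\ge0$. Since $\abs{\nabla\abs v}_A\le\abs{Dv}_A$, we find that $(1+\abs v^2)^{1/2}$ is a subsolution. So $v$ is locally bounded, and \eqref{eq:outer} says that $L\abs v^2=2\abs{Dv}_A^2$.

\emph{Step 2: splitting.} Let $T\in\A_Q$ have at least two distinct points, and let $d=d(T)$ be the least distance between two distinct ones. Let $v$ be a minimizer on $B_1$ with $\abs v\le1$ and put $g=\G(v,T)$. We claim that there is $\delta(T)>0$ such that
\begin{equation}\label{eq:split}
\abs{\{g>d/24\}}\le\delta(T)\quad\Longrightarrow\quad g\le d/12\ \text{ a.e. in }B_{1/2}.
\end{equation}
In this step constants may depend on $T$.

For $\abs S\le1$ put $H(S,1)=S$ and $H(S,0)=T$. If in addition $\G(S,T)\le d/4$, put $H(S,\tau)=\sum_i\dirac{T_i+\tau(S_i-T_i)}$ for $\tau\in[0,1]$, with the points labelled optimally. This map is well defined and Lipschitz. By the embedding and \cite[Theorem 1.7]{DS} it has a Lipschitz extension to $\{\abs S\le1\}\times[0,1]$.

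Let $\lambda\in[d/24,d/12]$ and $r<R<1$. Let $\zeta$ be a standard cutoff function between $B_r$ and $B_R$. We compare $v$ with
\[
v'=H(v,\tau),\qquad\tau=1-\zeta\min\bigl\{1,\tfrac32(1-\lambda/g)_+\bigr\}.
\]
On $\{g\le\lambda\}$ we have $v'=v$. On $\{\lambda<g<3\lambda\}$ we have $\tau g=g-\frac32\zeta(g-\lambda)$ and
\[
\abs{Dv'}_A^2=\abs{\nabla(\tau g)}_A^2+\tau^2\bigl(\abs{Dv}_A^2-\abs{\nabla g}_A^2\bigr).
\]
On this set, therefore, $\abs{Dv'}_A^2-\abs{Dv}_A^2$ is at most $-\frac34\abs{\nabla g}_A^2$ in $B_r$ and at most $C(\abs{\nabla g}^2+\abs{\nabla\zeta}^2)$ in $B_R\setminus B_r$. On $\{g\ge3\lambda\}$ we have $v'=T$ in $B_r$ and $\abs{Dv'}^2\le C(\abs{Dv}^2+\abs{\nabla\zeta}^2)$ in $B_R\setminus B_r$. With $e=\abs{\nabla g}^2\mathbf 1_{\{\lambda<g<3\lambda\}}+\abs{Dv}^2\mathbf 1_{\{g\ge3\lambda\}}$, minimality gives
\[
\int_{B_r}e\le C\int_{B_R\setminus B_r}e+\frac{C}{(R-r)^2}\abs{\{g>\lambda\}\cap B_R}.
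\]
By hole filling and the iteration lemma \cite[Lemma 6.1]{Giusti},
\[
\int_{B_r}\abs{\nabla(g-\lambda)_+}^2\le\frac{C}{(R-r)^2}\abs{\{g>\lambda\}\cap B_R}.
\]
Let $y_j$ be the measure of $\{g>\frac d{12}-2^{-j}\frac d{24}\}$ in the ball of radius $\frac12+2^{-j-2}$. Since $g$ is bounded, the last estimate and the Sobolev inequality in $W^{1,1}$ give $y_{j+1}\le C^{j+1}y_j^{1+1/m}$. Hence $y_j\to0$ if $y_0$ is small, which is \eqref{eq:split}.

\emph{Step 3: an alternative.} There is $\delta=\delta(m,Q,\Lambda)>0$ such that every minimizer $v$ on $B_2$ with average zero and $\abs v\le1$ satisfies one of the following:
\begin{itemize}
\item[(a)] $\abs v^2\le1-\delta$ a.e. in $B_1$;
\item[(b)] in $B_{1/2}$ the map $v$ is a sum of two minimizers with fewer values, and $\abs v\ge\frac12$.
\end{itemize}
Suppose that (a) fails. The function $h=1-\abs v^2\ge0$ satisfies $-Lh=2\abs{Dv}_A^2$, so $\int_{B_1}h\le C\delta$ by the weak Harnack inequality. Let $\omega$ be the barrier for $E=B_1$. Let $h_0\ge0$ solve $Lh_0=0$ in $B_{3/2}$ with the boundary values of $h$. Then
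\[
2\int\omega\abs{Dv}_A^2=\int\langle\nabla(h-h_0),\nabla\omega\rangle=\int_{B_1}(h-h_0)\le C\delta .
\]
By \eqref{eq:barrier} and the Poincar\'e inequality, $\int_{B_1}\G(v,T_0)^2\le C\delta$ for some $T_0$. The norm of $T_0$ is $1+O(\sqrt\delta)$ and its average is $O(\sqrt\delta)$. We may therefore take $T_0$ in the compact set of points of norm one and average zero.

Cover this set by finitely many balls with centers $T$ in it and radii $d(T)/48$. If $\delta$ is small, the hypothesis of \eqref{eq:split} holds for one of these centers. Then $\G(v,T)\le d(T)/12$ in $B_{1/2}$, which implies (b).

\emph{Step 4: conclusion.} We argue by induction on $Q$, the case $Q=1$ being trivial. Given $x$, apply Step 3 on the balls $B_{2^{-j}R}(x)$, after dividing $v$ by its essential supremum there. If (b) occurs once, then near $x$ the map $v$ agrees a.e. with a continuous map that does not vanish, by the induction hypothesis. Let $W$ be the open set of all points with this property. At $x\notin W$ only (a) can occur, so \eqref{eq:decay} holds with essential suprema. Setting $v=Q\dirac0$ on $\Omega\setminus W$ gives the continuous representative.
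\end{proof}

\section{Construction of the competitors}\label{sec:comp}
From now on $Q\ge2$ and $\sigma=1/Q$. Lebesgue measure on $\C$ is denoted by $dw$ or $ds$. Let $V=\{a\in\C^Q\colon\sum_ia_i=0\}$. For $a,b\in V$ put
\[
P_a(w)=\prod_i(w-a_i),\qquad \xi_{a,b}(w)=P_a(w)\sum_i\frac{b_i}{w-a_i}.
\]
Then $-\xi_{a,b}$ is the derivative of $P_a$ with respect to $a$ in the direction $b$. It is a polynomial of degree at most $Q-2$. For $r>0$ let
\[
k_r(t)=(r^2+t)^{-1-\sigma},\qquad\text{so that}\qquad\int_\C k_r(\abs s^2)\,ds=\pi Q\,r^{-2\sigma}.
\]

\subsection{Estimates for polynomials}
\begin{lemma}\label{lem:OT}
For all $a,b\in V$ and $r>0$,
\begin{equation}\label{eq:OT}
\int_\C k_r(\abs{P_a}^2)\,\abs{\xi_{a,b}}^2\,dw\le\pi Q\,r^{-2\sigma}\abs b^2 .
\end{equation}
There is $\kappa=\kappa(Q)\in(0,1)$ such that for $\abs a\le\kappa r^\sigma$ the right hand side can be divided by two.
\end{lemma}

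The exact constant in \eqref{eq:OT} is essential. The proof is the dual form of the twisted Bochner--Kodaira method, compare \cite{Berndtsson}.

\begin{proof}
Rescaling $w$ and $a$ by $r^\sigma$, we may take $r=1$. For $\abs a\le1$ the coefficients of $\xi_{a,b}$ are bounded by $C\abs a\abs b$, because $\xi_{0,b}=0$. Moreover $1+\abs{P_a}^2\ge c(1+\abs w^2)^Q$. So the integral is at most $C\abs a^2\abs b^2$, which proves the second assertion.

Write $P=P_a$, $\xi=\xi_{a,b}$ and $t=\abs P^2$. By Fatou's lemma it suffices to show, for distinct $a_i$ and $0<\gamma<\sigma$, that
\begin{equation}\label{eq:gamma}
X:=\int_\C\abs\xi^2(1+t)^{-1-\gamma}\,dw\le\frac\pi\gamma\abs b^2 .
\end{equation}
We claim that every $\phi\in C^\infty_c(\C,\C)$ satisfies
\begin{equation}\label{eq:dual}
\pi\sum_i\abs{\phi(a_i)}^2\le\frac1\gamma\int_\C\abs{\db\phi}^2\,\frac{(1+t)^{1+\gamma}}{t}\,dw .
\end{equation}
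Put $\beta=(1+t)^\gamma\phi$ and $\ell=\int_t^\infty\tau^{-1}(1+\tau)^{-\gamma}\,d\tau$. Since $\tau^{-1}\le\frac{1+t}t(1+\tau)^{-1}$ for $\tau\ge t$, we have
\begin{equation}\label{eq:ell}
0<\ell\le\frac{(1+t)^{1-\gamma}}{\gamma t}.
\end{equation}
As a function of $w$, $\ell$ lies in $W^{1,1}_{loc}$ and
\[
\partial\ell=-\frac{P'}{P}(1+t)^{-\gamma},\qquad
\db\partial\ell=-\pi\sum_i\delta_{a_i}+\gamma\abs{P'}^2(1+t)^{-1-\gamma}.
\]
Multiply $\db\partial\abs\beta^2=\abs{\partial\beta}^2+\abs{\db\beta}^2+2\Re(\bar\beta\,\partial\db\beta)$ by $\ell$ and integrate by parts. This gives
\begin{multline*}
\pi\sum_i\abs{\beta(a_i)}^2+\int\ell\abs{\partial\beta}^2\\
=\int\ell\abs{\db\beta}^2-2\Re\int\frac{P'}{P}\,\frac{\bar\beta\,\db\beta}{(1+t)^{\gamma}}+\gamma\int\frac{\abs{P'}^2\abs\beta^2}{(1+t)^{1+\gamma}} .
\end{multline*}
By \eqref{eq:ell} the right hand side is at most
\[
\int\frac{(1+t)^{1-\gamma}}{\gamma t}\,\Bigl\lvert\db\beta-\frac{\gamma P\overline{P'}}{1+t}\,\beta\Bigr\rvert^2
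=\frac1\gamma\int\abs{\db\phi}^2\,\frac{(1+t)^{1+\gamma}}{t}.
\]
Since $\beta(a_i)=\phi(a_i)$, this proves \eqref{eq:dual}.

The function $g=\bar\xi P(1+t)^{-1-\gamma}$ is smooth and of order $\abs w^{-2-2Q\gamma}$ at infinity. Its Cauchy transform $\phi=\frac1{\pi w}*g$ is therefore smooth, with $\db\phi=g$ and $\phi=O(\abs w^{-1})$. Apply \eqref{eq:dual} to $\phi$ cut off at scale $R$. The term in which the derivative falls on the cutoff has squared weighted norm $O(R^{2Q\gamma-2})$, and this tends to zero because $Q\gamma<1$. Hence $\pi\sum_i\abs{\phi(a_i)}^2\le X/\gamma$. On the other hand
\[
X=\int\frac\xi P\,g\,dw=\sum_ib_i\int\frac{g(w)}{w-a_i}\,dw=-\pi\sum_ib_i\,\phi(a_i).
\]
By the Cauchy--Schwarz inequality $X^2\le\pi\abs b^2X/\gamma$, which is \eqref{eq:gamma}.
\end{proof}

We also need two bounds on the area of the sublevel sets of $P_a$:
\begin{equation}\label{eq:area}
\abs{\{\abs{P_a}^2<t\}}\le C\min\Bigl\{t^\sigma,\ \bigl(t/\abs a^2\bigr)^{\frac1{Q-1}}\Bigr\},\qquad a\in V .
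\end{equation}
Let $\rho(w)$ be the distance from $w$ to the nearest root. The first bound follows from $\abs{P_a}\ge\rho^Q$. Since $\sum_i\abs{w-a_i}^2\ge\abs a^2$, the farthest root has distance at least $\abs a/\sqrt Q$ from $w$. So $\abs{P_a}\ge c\abs a\rho^{Q-1}$, which gives the second bound.

\subsection{Averaging over the constant term}
Fix $0<r<1$. We denote by $C_r$ constants that may also depend on $r$. Define
\[
k=k_r-k_1,\qquad d\nu(s)=k(\abs s^2)\,ds,\qquad K(t)=\int_t^\infty k .
\]
Then $\nu$ is a positive measure of mass $\pi Q(r^{-2\sigma}-1)$, and
\begin{equation}\label{eq:kbounds}
0<k(t)\le\min\{t^{-1-\sigma},\,2t^{-2-\sigma}\},\qquad k(t)\le C_r(1+t)^{-2-\sigma}.
\end{equation}
For $a\in V$ put
\[
J(a)=\int_\C K(\abs{P_a}^2)\,dw,\qquad I(a)=\int_\C k(\abs{P_a}^2)\abs{P_a}^2\,dw .
\]
The function $J$ is smooth and invariant under permutations. Differentiating under the integral, and differentiating $J(\lambda a)=\lambda^2\int K(\lambda^{2Q}\abs{P_a}^2)\,dw$ at $\lambda=1$, we obtain
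\begin{equation}\label{eq:DJ}
DJ(a)b=2\Re\int k(\abs{P_a}^2)\,\overline{P_a}\,\xi_{a,b}\,dw,\qquad DJ(a)a=2J(a)-2QI(a).
\end{equation}

\begin{lemma}\label{lem:J}
On $V$ we have $J+I+\abs{DJ}\le C_r$. With $C$ independent of $r$,
\begin{equation}\label{eq:J}
J(a)\le C\Bigl(1+\log^+\frac1{\abs a}\Bigr),\qquad J(a)-QI(a)\le C .
\end{equation}
\end{lemma}

\begin{proof}
By the layer cake formula and the first bound in \eqref{eq:area},
\begin{equation}\label{eq:layer}
\int_\C\rho^2k_\rho(\abs{P_a}^2)\,dw\le C\int_0^\infty\frac{\rho^2t^\sigma}{(\rho^2+t)^{2+\sigma}}\,dt=C\qquad\text{for all }\rho>0 .
\end{equation}
Since $K(t)+tk(t)\le C_rk_1(t)$, this gives $J+I\le C_r$. The bound on $DJ$ then follows from \eqref{eq:DJ}, the Cauchy--Schwarz inequality and Lemma \ref{lem:OT}.

Next, $J(a)=\int_0^\infty\abs{\{\abs{P_a}^2<t\}}\,k(t)\,dt$. With $t_a=\min\{1,\abs a^{2Q}\}$, \eqref{eq:area} and \eqref{eq:kbounds} give
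\[
J(a)\le C\int_0^{t_a}\Bigl(\frac t{\abs a^2}\Bigr)^{\frac1{Q-1}}\frac{dt}{t^{1+\sigma}}+C\int_{t_a}^1\frac{dt}t+C\int_1^\infty\frac{dt}{t^2}\le C\Bigl(1+\log^+\frac1{\abs a}\Bigr).
\]
Finally $K(t)=Q(r^2+t)^{-\sigma}-Q(1+t)^{-\sigma}$, so that
\[
K(t)-Qtk(t)=Qr^2k_r(t)-Qk_1(t).
\]
The last assertion now follows from \eqref{eq:layer}.
\end{proof}

For $a\in V$, $h\ge0$ and $s\in\C$ let $\Psi_s(a,h)\in\A_Q$ be the $Q$-tuple of roots of $P_a-sh^Q$. Let
\[
\Theta(a,h)=h\,J(a/h)\quad\text{for }h>0,\qquad\Theta(a,0)=0 .
\]
Both are invariant under permutations of $a$. By Lemma \ref{lem:J} and \eqref{eq:DJ}, $\Theta$ is Lipschitz and $0\le\Theta\le C_rh$.

Let $h>0$. For all but finitely many $s$ the roots $w_1,\dots,w_Q$ of $P_a-sh^Q$ are simple. They then depend smoothly on the coefficients. We denote by a dot the derivative with respect to $(a,h)$ in a direction $(b,\dot h)\in V\times\R$.

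\begin{lemma}\label{lem:avg}
For $h>0$, with $C$ independent of $r$,
\begin{multline}\label{eq:avg}
\int\Bigl(\sum_i\abs{\dot w_i}^2-\abs b^2\Bigr)d\nu(s)\\
\le-\frac{\pi Q}{2r^{2\sigma}}\abs b^2\,\mathbf 1_{\{\abs a\le\kappa r^\sigma h\}}+\pi Q\abs b^2+Q\,\dot h\,\dot\Theta+C\dot h^2 .
\end{multline}
Moreover, for all $a,a'\in V$ and $h,h'\ge0$,
\begin{equation}\label{eq:lip}
\int\G\bigl(\Psi_s(a,h),\Psi_s(a',h')\bigr)^2\,d\nu(s)\le C_r\bigl(\abs{a-a'}^2+\abs{h-h'}^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The $w_i$ are the solutions of $F(w)=s$, where $F=P_a/h^Q$. So $\dot w_i=-\dot F(w_i)/F'(w_i)$, with $\dot F=-\xi_{a,b}/h^Q-QF\dot h/h$. We change variables by $s=F(w)$, whose Jacobian is $\abs{F'}^2$, and then rescale $w$ by $h$. Writing $P=P_{a/h}$ and $\xi=\xi_{a/h,\,b}$, we obtain
\begin{equation}\label{eq:change}
\int\sum_i\abs{\dot w_i}^2\,d\nu=\int_\C k(\abs P^2)\,\abs{\xi+Q\dot hP}^2\,dw .
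\end{equation}
By \eqref{eq:DJ} the right hand side equals
\[
\int k(\abs P^2)\abs\xi^2\,dw+Q\dot h\,DJ\,b+Q^2I\dot h^2,
\]
where $J$, $DJ$ and $I$ are evaluated at $a/h$. Again by \eqref{eq:DJ}, $\dot\Theta=DJ\,b+(2QI-J)\dot h$. Hence the left hand side of \eqref{eq:avg} equals
\begin{multline*}
\Bigl[\int k_r(\abs P^2)\abs\xi^2-\pi Qr^{-2\sigma}\abs b^2\Bigr]
+\Bigl[\pi Q\abs b^2-\int k_1(\abs P^2)\abs\xi^2\Bigr]\\
+Q\dot h\dot\Theta+Q(J-QI)\dot h^2 .
\end{multline*}
We estimate the first bracket by Lemma \ref{lem:OT}, the second by $\pi Q\abs b^2$, and the last term by \eqref{eq:J}. This proves \eqref{eq:avg}.

Inequality \eqref{eq:lip} is trivial if $h=h'=0$. Otherwise join $(a,h)$ to $(a',h')$ by a segment. For all but finitely many $s$, the discriminant of the polynomial defining $\Psi_s$ is a nonzero polynomial along the segment. So the roots move continuously, and smoothly away from finitely many points. The squared distance between the endpoints is then at most the integral of $\sum_i\abs{\dot w_i}^2$ along the segment. It remains to note that \eqref{eq:change} is at most $C_r(\abs b^2+\dot h^2)$, by Lemmas \ref{lem:OT} and \ref{lem:J}.
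\end{proof}

\subsection{The energy on sublevel sets}
Let $v$ be a minimizer with average zero and let $U\subset\subset\Omega$ be open and connected. Let $f\ge0$ be bounded and not a.e. zero in $U$, and let $\chi\in W^{1,2}_0(U)$ solve $-L\chi=f$ in $U$. Then $\chi$ is continuous and positive in $U$. We extend it by zero and put
\[
\J=\int_U\abs{Dv}_A^2+\int_{U\cap\{f>0\}}f\chi\Bigl(1+\log^+\frac\chi{\abs v}\Bigr).
\]
Note that $\int\abs{\nabla\chi}_A^2=\int f\chi\le\J$.

\begin{proposition}\label{prop:sublevel}
For every $\epsilon>0$,
\begin{equation}\label{eq:sublevel}
\int_{U\cap\{\abs v\le\epsilon\chi\}}\abs{Dv}_A^2\le C\,\J\,\epsilon^2 .
\end{equation}
\end{proposition}

\begin{proof}
This is trivial for $\epsilon\ge\kappa$, so let $\epsilon=\kappa r^\sigma$ with $0<r<1$. Consider the maps $v^s=\Psi_s(v,\chi)$ of \eqref{eq:block}. They agree with $v$ outside $U$ and satisfy $\abs{v^s}\le C(\abs v+\abs s^\sigma\chi)$.

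We first check that they are Sobolev maps. By \eqref{eq:lip}, for $\Omega'\subset\subset\Omega$ and small $y\in\R^m$,
\[
\int\!\!\int_{\Omega'}\G\bigl(v^s(x+y),v^s(x)\bigr)^2\,dx\,d\nu(s)\le C_r\abs y^2\int_\Omega\bigl(\abs{Dv}^2+\abs{\nabla\chi}^2\bigr).
\]
By Fatou's lemma, for $\nu$-a.e. $s$ and each coordinate direction, a sequence of difference quotients of $v^s$ (composed with Almgren's embedding) is bounded in $L^2(\Omega')$. So $v^s\in W^{1,2}(\Omega,\A_Q)$ for $\nu$-a.e. $s$, and minimality gives
\begin{equation}\label{eq:min}
0\le\int\!\!\int_U\bigl(\abs{Dv^s}_A^2-\abs{Dv}_A^2\bigr)\,dx\,d\nu(s).
\end{equation}

At a.e. $x\in U$ the maps $v$ and $\chi$ are approximately differentiable, and $\sum_i\nabla v_i=0$. For all but finitely many $s$, the approximate differential of $v^s$ at such a point is given by the implicit function theorem. We apply \eqref{eq:avg} to the derivatives along the $m$ columns of $A(x)^{1/2}$ and sum. With $\theta=\Theta(v,\chi)$, \eqref{eq:min} becomes
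\[
\frac{\pi Q}{2r^{2\sigma}}\int_{U\cap\{\abs v\le\epsilon\chi\}}\abs{Dv}_A^2\le\pi Q\int_U\abs{Dv}_A^2+Q\int_U\langle\nabla\chi,\nabla\theta\rangle+C\int_U\abs{\nabla\chi}_A^2 .
\]
Since $\Theta$ is Lipschitz and $0\le\theta\le C_r\chi$, we have $\theta\in W^{1,2}_0(U)$. The equation for $\chi$ and \eqref{eq:J} give
\[
\int_U\langle\nabla\chi,\nabla\theta\rangle=\int_Uf\chi\,J(v/\chi)\le C\J .
\]
This proves \eqref{eq:sublevel}.
\end{proof}

\section{The measure of the set $Z$}\label{sec:measure}
We keep $U$, $f$, $\chi$ and $\J$ as in Proposition \ref{prop:sublevel} and assume that $\J<\infty$. For $T\in\N$ define
\[
\psi_T=\min\Bigl\{T,\ \log^+\frac\chi{\abs v}\Bigr\}\in W^{1,2}_{loc}(U).
\]
Its gradient vanishes a.e. outside $\{e^{-T}\chi<\abs v\le\chi\}$. On the set $\{e^{-j-1}\chi<\abs v\le e^{-j}\chi\}$ we have $\chi\abs{\nabla\psi_T}_A\le\abs{\nabla\chi}_A+e^{j+1}\abs{Dv}_A$. Summing \eqref{eq:sublevel} over $j=0,\dots,T-1$, we obtain
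\begin{equation}\label{eq:log}
\int_U\chi^2\abs{\nabla\psi_T}^2\le C\,\J\,T .
\end{equation}
This is a capacity estimate for the neighborhoods of $Z$. We convert it into a bound on the measure by a potential argument of Frostman type.

\begin{lemma}\label{lem:measure}
$\displaystyle\int_{Z\cap U}\chi^2\,d\h^{m-2}\le C\J$.
\end{lemma}

\begin{proof}
As $T\to\infty$, the functions $\psi_T/T$ converge boundedly to $\mathbf 1_Z$. By \eqref{eq:log} their gradients converge to zero in $L^2_{loc}(U)$. So $\mathbf 1_Z$ is a.e. constant in $U$. Since $\J<\infty$, the continuous map $v$ does not vanish identically in $U$. Therefore $\abs{Z\cap U}=0$ and
\begin{equation}\label{eq:small}
\psi_T/T\to0\quad\text{in }L^1_{loc}(U).
\end{equation}

The measure of a compact set is the supremum of the measures of its compact subsets of finite measure, and on a set of finite measure the upper density is bounded a.e. by a dimensional constant, \cite[Theorems 8.13 and 6.2]{Mattila}. By Egorov's theorem it thus suffices to prove $\int\chi^2\,d\mu\le C\J$ for the restriction $\mu$ of $\h^{m-2}$ to a compact set $Y\subset Z\cap U$ for which there is $\rho_0>0$ with
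\[
\mu(B_\rho(y))\le C\rho^{m-2}\qquad\text{for all }y\in\R^m\text{ and }\rho\le\rho_0 .
\]
Decreasing $\rho_0$, we may assume that for each $x\in Y$ we have $B_{2\rho_0}(x)\subset U$ and $\frac12\chi(x)\le\chi\le2\chi(x)$ on $B_{\rho_0}(x)$. Let $\rho_j=2^{-j}\rho_0$.

By \eqref{eq:decay} there is an integer $n\le CT+C_Y$, with $C_Y$ independent of $T$, such that $\psi_T=T$ on $B_{\rho_n}(x)$ for all $x\in Y$. By \eqref{eq:small}, for large $T$ the mean of $\psi_T$ over $B_{\rho_0}(x)$ is at most $T/2$ for all $x\in Y$. Comparing the means over consecutive balls with the Poincar\'e inequality in $L^1$, we get
\[
T\le C\sum_{j=0}^n\rho_j^{1-m}\int_{B_{\rho_j}(x)}\abs{\nabla\psi_T}\qquad\text{for all }x\in Y .
\]
Multiply by $\chi(x)^2$ and integrate with respect to $\mu$. With $W_j(y)=\rho_j^{1-m}\int_{B_{\rho_j}(y)}\chi\,d\mu$ this gives
\begin{equation}\label{eq:pot}
T\int\chi^2\,d\mu\le C\int_U\chi\abs{\nabla\psi_T}\sum_{j=0}^nW_j\,dy .
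\end{equation}
The growth bound on $\mu$ gives $W_i\le C\chi/\rho_i$, and Fubini's theorem gives $\int\chi W_j\,dy\le C\rho_j\int\chi^2\,d\mu$. Since $\sum_{i\le j}\rho_i^{-1}\le2\rho_j^{-1}$,
\[
\int\Bigl(\sum_{j=0}^nW_j\Bigr)^2dy\le2\sum_{j=0}^n\sum_{i\le j}\int W_iW_j\,dy\le C(n+1)\int\chi^2\,d\mu .
\]
We insert this and \eqref{eq:log} into \eqref{eq:pot}. By the Cauchy--Schwarz inequality,
\[
\int\chi^2\,d\mu\le C\,\J\,\frac{n+1}T .
\]
Letting $T\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $f$ is not a.e. zero and that the right hand side of \eqref{eq:main} is finite. Exhaust $\Omega$ by an increasing sequence of connected open sets $U_j\subset\subset\Omega$, and let $\chi_j\in W^{1,2}_0(U_j)$ solve $-L\chi_j=f$. The $\chi_j$ increase by the maximum principle and converge to $\chi$ in $W^{1,2}$. The convergence is locally uniform by Harnack's inequality. For large $j$, Proposition \ref{prop:sublevel} and Lemma \ref{lem:measure} apply to $U_j$ and $\chi_j$. Since $\chi_j\le\chi$, the corresponding quantities $\J$ are bounded by the sum of the two integrals on the right of \eqref{eq:main}. The theorem follows by monotone convergence.
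\end{proof}

\section{Applications}\label{sec:appl}
\subsection{The singular set}
As in \cite{DS}, a point is called regular if in a neighborhood of it $u=\sum_i\dirac{u_i}$, where the $u_i$ solve $Lu_i=0$ and any two of them are either identical or nowhere equal. The complement of the set of regular points is $\sing(u)$. When $A$ is the identity, the following result is due to Almgren \cite{Almgren} for the dimension bound, and to C.~De Lellis, A.~Marchese, E.~Spadaro and D.~Valtorta \cite{DMSV} for the measure bounds; see also \cite{KW}. In that case it holds for targets of any dimension.

\begin{corollary}\label{cor:sing}
Let $u$ be a minimizer. Then either $u\equiv Q\dirac\eta$, or $Z$ has locally finite $\h^{m-2}$ measure. In both cases $\sing(u)$ is relatively closed and has $\sigma$-finite $\h^{m-2}$ measure. In particular $\dim_\h\sing(u)\le m-2$, and $\sing(u)$ is countable if $m=2$.
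\end{corollary}

\begin{proof}
If $u\equiv Q\dirac\eta$, every point is regular. Otherwise choose a ball $B\subset\subset\Omega\setminus Z$ and let $f=\mathbf 1_B$. Then the right hand side of \eqref{eq:main} is finite, and $\chi$ is positive and continuous. So $Z$ has locally finite measure.

By continuity, every point of $\Omega\setminus Z$ lies in a ball on which $u$ is the sum of two minimizers with fewer values and with disjoint ranges. In that ball $\sing(u)$ is the union of their singular sets. Countably many such balls cover $\Omega\setminus Z$, and we conclude by induction on $Q$.
\end{proof}

The proof does not give rectifiability, and it does not decide whether the whole of $\sing(u)$ has locally finite measure when $Q\ge3$.

\subsection{Unique continuation}
For $m\ge3$, K.~Miller \cite{Miller} constructed a H\"older continuous $A$ and a nontrivial solution of $Lw=0$ that vanishes on an open set. So even two distinct solutions can agree on an open set. By Corollary \ref{cor:sing} such a pair is never minimizing. The next result makes this quantitative.

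\begin{corollary}\label{cor:linear}
Let $u$ be a minimizer, $B_2\subset\subset\Omega$ and $M=\sup_{B_2}\abs v>0$. Let $N\ge0$ be such that $\abs v\ge e^{-N}M$ on a subset of $B_1$ of measure at least $\frac12\abs{B_1}$. Then
\begin{align}
\h^{m-2}(Z\cap B_1)&\le C(1+N),\label{eq:linear}\\
\abs{\{x\in B_1\colon\abs v\le\epsilon M\}}&\le\frac{C(1+N)}{\log(1/\epsilon)}\qquad\text{for all }0<\epsilon<1 .\label{eq:remez}
\end{align}
\end{corollary}

\begin{proof}
Normalize $M=1$. Take $U=B_{3/2}$ and $f=\mathbf 1_E$, where $E$ is the given subset. Then $\chi$ satisfies \eqref{eq:barrier}. Identity \eqref{eq:outer}, with $\varphi$ the square of a cutoff function, gives $\int_U\abs{Dv}_A^2\le C$. Hence $\J\le C(1+N)$, and \eqref{eq:linear} follows from Lemma \ref{lem:measure}.

By \eqref{eq:log} we have $\int_{B_1}\abs{\nabla\psi_T}^2\le C(1+N)T$, while $\psi_T\le N+C$ on $E$. For $T\ge2(N+C)$ the Poincar\'e inequality therefore gives
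\[
\abs{\{\psi_T=T\}\cap B_1}\le C(1+N)/T .
\]
The set in \eqref{eq:remez} lies in $\{\psi_T=T\}$ as long as $e^T\le c/\epsilon$. This proves \eqref{eq:remez} when $\log(1/\epsilon)$ exceeds a large multiple of $1+N$. In the remaining range \eqref{eq:remez} is trivial.
\end{proof}

\begin{example}
The linear growth in \eqref{eq:linear} is optimal. Let $A$ be the identity, and let $p$ be a monic polynomial in $z=x_1+ix_2$ with $n$ distinct zeros close to the origin. The $Q$-tuple $v$ of $Q$-th roots of $p$ is a minimizer. For $m=2$ see \cite{Almgren}, \cite{Spadaro}; the case $m>2$ follows by slicing. The hypothesis of Corollary \ref{cor:linear} holds with $N=Cn$, while $\h^{m-2}(Z\cap B_1)\ge cn$.
\end{example}

\subsection{Branch points near the boundary}
In the examples of \cite{Hirsch} every singular point belongs to $Z$, and these points accumulate on a boundary set of any prescribed dimension in $(0,1]$. The positive results in \cite{DDHM} and \cite{DZ} concern special boundary conditions on a regular interface. Theorem \ref{thm:main} assumes nothing about the trace.

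\begin{corollary}\label{cor:boundary}
Let $u\in W^{1,2}(\Omega,\A_Q(\C))$ be a minimizer with $u\not\equiv Q\dirac\eta$.
\begin{itemize}
\item[(i)] If $\partial\Omega$ is Lipschitz, there is $\beta=\beta(\Omega,\Lambda)<\infty$ such that
\[
\int_Z\dist(x,\partial\Omega)^\beta\,d\h^{m-2}<\infty .
\]
\item[(ii)] If $A$ is the identity and $\partial\Omega$ is $C^2$, this holds with $\beta=2$.
\end{itemize}
\end{corollary}

\begin{proof}
With $f=\mathbf 1_B$ as in the proof of Corollary \ref{cor:sing}, we have $\int_Z\chi^2\,d\h^{m-2}<\infty$. Near the boundary $\chi$ is a positive solution of $L\chi=0$. In case (i), Harnack chains show that $\chi$ is bounded below by a positive multiple of $\dist(\cdot,\partial\Omega)^{\beta/2}$ for some $\beta(\Omega,\Lambda)$. In case (ii), Hopf's lemma gives the same with $\beta=2$.
\end{proof}

\begin{remark}
For the roots of a bounded holomorphic function on the disc, the Blaschke condition gives the exponent $1$. We do not know whether the exponent $2$ in (ii) is optimal for general minimizers.
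\end{remark}

\subsection{Nonquadratic energies}
Since $A$ is only required to be measurable, it may depend on the minimizer itself.

\begin{corollary}
Let $\Phi\colon\Omega\times[0,\infty)\to\R$ be measurable in $x$, and concave and $C^1$ in $t$, with $\Phi(x,0)=0$ and $\Lambda^{-1}\le\partial_t\Phi\le\Lambda$. Suppose that $u\in W^{1,2}(\Omega,\A_Q(\C))$ minimizes $\int_\Omega\Phi(x,\abs{Du}^2)$ with respect to compactly supported perturbations. Then $u$ is a minimizer for $A=\partial_t\Phi(x,\abs{Du}^2)\,\mathrm{Id}$. In particular $u$ is continuous, and outside a relatively closed set of $\sigma$-finite $\h^{m-2}$ measure it splits locally into single-valued sheets, any two of which are identical or disjoint.
\end{corollary}

\begin{proof}
For every competitor $u'$, concavity gives
\[
0\le\int\Phi(x,\abs{Du'}^2)-\Phi(x,\abs{Du}^2)\le\int\partial_t\Phi(x,\abs{Du}^2)\bigl(\abs{Du'}^2-\abs{Du}^2\bigr).
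\]
Now apply Lemma \ref{lem:cont} and Corollary \ref{cor:sing}.
\end{proof}

\end{document}
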